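\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,slashed}
\numberwithin{equation}{section}
\newtheorem{rough}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{A scattering construction of extremal black holes\\ settling down at polynomial rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct solutions of the Einstein--Maxwell equations, without symmetry, that settle down at inverse polynomial rates to extremal Reissner--Nordstr\"om, or to any Majumdar--Papapetrou configuration of extremal black holes. The radiation through each event horizon and through null infinity is prescribed freely. The solution is $C^k$ up to the horizons and conformally $C^k$ at null infinity if the data decay at a sufficiently fast polynomial rate, and it is smooth if they decay superpolynomially. This solves a problem posed by Angelopoulos, Aretakis and Gajic. The main step is a polynomial bound, without loss of derivatives, for the linearised equations.
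\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Introduction and background}

In the scattering problem for the Einstein--Maxwell equations
\begin{equation}\label{EM}
\mathrm{Ric}_{ab}=2\mathbf T_{ab},\qquad \nabla^aF_{ab}=0,\qquad F=dA,\qquad
\mathbf T_{ab}=F_{ac}F_b{}^c-\tfrac14g_{ab}F_{cd}F^{cd},
\end{equation}
one prescribes the radiation on the future event horizon $\mathcal H^+$ and on future null infinity $\mathcal I^+$, and solves backwards in time. In vacuum, Dafermos, Holzegel and Rodnianski \cite{DHR} solved this problem for \emph{exponentially} decaying data. Forward evolution, however, is expected to produce polynomial tails. On sub-extremal black holes such tails generically make even linear scalar waves singular at $\mathcal H^+$, because the redshift becomes a blueshift in backwards evolution \cite{DRS,DS}.

Angelopoulos, Aretakis and Gajic \cite{AAG} showed that this obstruction is absent for the linear wave equation on extremal Reissner--Nordstr\"om (ERN). There, polynomially decaying data give solutions whose regularity at $\mathcal H^+$ improves with the decay rate. In \cite[Section 1.4]{AAG} they asked for the corresponding construction of dynamical extremal black holes. Existence for \eqref{EM} with polynomially decaying data was later stated as part of a conjecture by Angelopoulos and Kadar \cite[Conjecture 1.2]{AK}.

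The difficulty is that the linearisation of \eqref{EM} is a tensorial system with no evident coercive energy. A direct energy estimate loses a factor $e^{Ct}$, which polynomially decaying data cannot compensate.

\subsection{Overview of the main theorems}

We work with the Majumdar--Papapetrou (MP) family, which describes $n\ge1$ extremal black holes in equilibrium. The case $n=1$ is ERN.

\begin{rough}[Rough version of Theorem \ref{main}]
Fix an MP spacetime. Arbitrary gravitational and electromagnetic scattering data on its horizons and on $\mathcal I^+$, decaying at a sufficiently fast polynomial rate, are attained by a solution of \eqref{EM} that settles down to it. The solution has any prescribed finite regularity up to the horizons and $\mathcal I^+$ if the rate is large enough. It is smooth if the data decay superpolynomially.
\end{rough}

No symmetry, smallness or analyticity of the data is assumed, and the data on the different boundary components are independent. The proof rests on a quantitative form of the following linear statement.

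\begin{rough}[Rough version of Theorem \ref{linear}]
On any MP spacetime, solutions of the linearised Einstein--Maxwell equations with compactly supported data grow at most polynomially, modulo gauge.
\end{rough}

The first theorem answers the question in \cite{AAG} and proves the existence part of the conjecture in \cite{AK} in the non-rotating case. We do not treat rotating horizons, nor the other part of that conjecture, which asserts that the regularity is generically finite. We do not compute the required decay rate, and we make no claim about nonlinear forward stability.

\subsection{Related works}

Angelopoulos and Kadar \cite{AK} construct regular scattering solutions of semilinear scalar equations on fixed extremal backgrounds. Like them, we first build an approximate solution and then correct it by backwards estimates. For the forward problem, see \cite{Ar} for the horizon instability, including on MP spacetimes, and \cite{Mo,Ap} for gravitational and electromagnetic perturbations of Reissner--Nordstr\"om. Nonlinear stability of ERN in spherical symmetry is proved in \cite{AKU}.

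Several ingredients below come from earlier work. Canonical energy as a stability criterion is developed in \cite{HW,Ke}, and the use of maximal slicing to show that its kinetic part is positive comes from \cite{PW}. The positivity of its potential part is a second-order form of the mass--charge inequality \cite{GH}, which we prove by a Fourier computation in the manner of \cite{BD}. The nilpotent structure of tensor transport along null geodesics is exploited in \cite{Hi}. The vector fields we use near the boundary are those of \cite{HV}, and the propagation of the gauge condition along the boundary follows \cite{Re}.

\subsection{Overview of paper}

Sections \ref{geom}--\ref{ideas} contain the setting, the precise statements and an outline. Sections \ref{struct} and \ref{back} treat the linearised equations on the MP background. Section \ref{approx} constructs the approximate solution, Section \ref{dyn} proves the linear estimate around it, and Section \ref{final} constructs the exact solution.

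\section{Geometry and notation}\label{geom}

\subsection{Black hole exterior}

Fix distinct points $z_1,\dots,z_n\in\R^3$ and masses $M_i>0$. On $\R\times\Sigma$, where $\Sigma=\R^3\setminus\{z_1,\dots,z_n\}$, the MP solution $\Phi_0=(g_0,A_0)$ is
\[
g_0=-U^{-2}dt^2+U^2|dy|^2,\qquad A_0=U^{-1}dt,\qquad U=1+\sum_i\frac{M_i}{|y-z_i|}.
\]
Its scalar wave operator is $\square=-U^2\p_t^2+U^{-2}\Delta$. In particular, the Cartesian coordinates $y^0=t,y^1,y^2,y^3$ are harmonic. The optical metric $U^4|dy|^2$ is complete, so the spacetime is globally hyperbolic.

\subsection{The horizons and null infinity}

There are $n+1$ ends, labelled by $e\in\{1,\dots,n,\infty\}$. In each we choose coordinates $(u,x,\theta)$, with $\p_u=\p_t$, $x\ge0$ and $\theta\in\s^2$, and a conformal factor $\Omega$. The round metric is $\mathring g$.

Near $z_i$, put $\varrho=|y-z_i|$ and write $U=U_*+O(\varrho)$ with $U_*=M_i/\varrho+c_i$. If $dv=dt+U_*^2d\varrho$, then
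\[
g_0=-U^{-2}dv^2+2(U_*/U)^2dv\,d\varrho+(U^2-U_*^4U^{-2})d\varrho^2+U^2\varrho^2\mathring g .
\]
Thus $g_0$ and $F_0=dA_0$ extend smoothly to the horizon $\mathcal H_i^+=\{\varrho=0\}$ \cite{HH}, and $\nabla\p_t=0$ there. Pass to stationary Gaussian null coordinates, rescale the affine parameter $x$ by a constant, and set $\Omega=M_i^{-1}$. Then
\begin{equation}\label{gnc}
\Omega^2g_0=2\,du\,dx-(x^2+O(x^3))du^2+O(x^2)\,du\,d\theta+\mathring g+O(x)\,d\theta\,d\theta .
\end{equation}
Moreover $(F_0)_{uA}=O(x)$, and $t-u-x^{-1}$ is a multiple of $\log x$ plus a smooth function of $(x,\theta)$.

At infinity, put $r=|y|$, $x=\Omega=1/r$ and $u=t-r-2(\sum_iM_i)\log r$. Then $\mathcal I^+=\{x=0\}$. In every end, the inverse of $\breve g=\Omega^2g_0$ is smooth up to $x=0$ and satisfies
\begin{equation}\label{inv}
\begin{gathered}
\breve g^{uu},\ \breve g^{uA}=O(1),\qquad \breve g^{ux}=1+O(x),\qquad \breve g^{xx}=x^2+O(x^3),\\
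\breve g^{xA}=O(x^2),\qquad \breve g^{AB}=\mathring g^{AB}+O(x).
\end{gathered}
\end{equation}
We extend $\Omega$ to a positive function on $\Sigma$. Attaching the spheres $\{x=0\}$ to $\Sigma$ gives a compact manifold with boundary $\overline\Sigma$.

\subsection{Foliations}

By \eqref{inv}, $u-cx$ has timelike gradient near $x=0$ if $c$ is large. Set $H=t-u+cx$ in the ends and $\tau=t-\vartheta(H)$. Here $0\le\vartheta'\le1$, $\vartheta(H)=H$ for large $H$, and $\vartheta$ is constant below a large threshold. Then $\tau$ is a global time function, equal to $u-cx$ near the boundary. The compactified spacetime is $\R_\tau\times\overline\Sigma$.

We also use $\rho=t+\delta(U+\langle y\rangle)$, with $\delta>0$ so small that $U^{-2}|\nabla_y\rho|\le\frac12$. Its gradient is timelike. Estimates take place in the following subsets of $\R\times\Sigma$:
\[
\cD=\{t\ge1\},\qquad \cR=\{\tau\ge\tau_0\},\quad \tau_0\text{ large}.
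\]
On $\cR$ we have $\rho\sim t$, and $t\sim\tau+x^{-1}$ in the ends. The sets $\cD\cap\{\rho\le T\}$ and $\cR\cap\{t\le T\}$ are compact.

\subsection{Additional notation}

We fix a smooth cutoff $\chi$ with values in $[0,1]$, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Unless stated otherwise, tensors are expressed in Cartesian components and $\p$ stands for the derivatives $\p/\p y^\mu$. A function is \emph{tempered} if each of its derivatives is bounded by a power of $\rho$. All background operators below have tempered coefficients. The letter $N$ denotes an exponent that may increase from line to line.

\section{Scattering data and energy spaces}

\subsection{Scattering data}

\emph{Scattering data} $\mathfrak d$ consist, for each end $e$, of a trace-free symmetric $2$-tensor $\sigma_e(u)$ and a $1$-form $\alpha_e(u)$ on $(\s^2,\mathring g)$, depending smoothly on $(u,\theta)\in[1,\infty)\times\s^2$. We set
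\[
\|\mathfrak d\|_p=\max_e\ \max_{j\le p}\ \sup_u\ u^p\,\|\p_u^j(\sigma_e,\alpha_e)\|_{C^p(\s^2)}.
\]
We write $e^\sigma$ for the metric $\mathring g(\exp(\sigma)\,\cdot,\cdot)$, whose area form is the round one.

The symbol $\cO$ denotes a function of $(u,x,\theta)$, smooth up to $x=0$, whose derivatives of order at most $q$ are $O(u^{-q})$. Here $q$ can be made as large as we wish by assuming $\|\mathfrak d\|_p<\infty$ with $p$ large. This property survives any fixed number of differentiations, multiplications by $u$ and integrations from $u=\infty$. If $\|\mathfrak d\|_p<\infty$ for all $p$, it holds for all $q$.

\subsection{Weighted Sobolev spaces}

On $\cD$ or $\cR$, let $H^m_B$ be the space with norm
\[
\|\psi\|_{m,B}=\sum_{j\le m}\|\rho^B\p^j\psi\|_{L^2(dt\,dy)} .
\]
Applying the Euclidean inequalities on balls of radius comparable to $\rho^{-1}$ gives
\begin{align}
\sup\rho^{B-N}|\p^j\psi|&\lesssim\|\psi\|_{j+3,B},\label{sob}\\
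\|\psi\psi'\|_{j,B+B'-N}+\|[\p^j,\psi]\p\psi'\|_{0,B+B'-N}&\lesssim\|\psi\|_{m,B}\|\psi'\|_{j,B'}\qquad(m\ge\max(j,4)),\label{moser}\\
\|\psi\|_{m-1,B}&\le\epsilon\|\psi\|_{m,0}+C_\epsilon\|\psi\|_{0,N(m,B)}.\label{interp}
\end{align}
On $\cD$, for compactly supported $\psi$, we also have
\begin{equation}\label{ell}
\|\p_y^2\psi\|_{0,B}\lesssim\|\Delta\psi\|_{0,B+N}+\|\psi\|_{1,B+N}.
\end{equation}
Functions on $\cR$ are extended to $\{\tau\ge\tau_0-1\}$ by reflection in $t$ and a cutoff. This costs a power of $\rho$ and preserves upper bounds for $t$ and $\tau$ on the support.

We use without comment the standard existence, uniqueness and domain of dependence theorems for wave systems with scalar principal part.

\section{Main theorems}

\begin{theorem}\label{main}
Fix an MP solution $(g_0,A_0)$ with $n\ge1$. For every $k\ge2$ there is $p$ with the following property. If $\|\mathfrak d\|_p<\infty$, then there are $\tau_1$ and a solution $(g,A)$ of \eqref{EM} on $\{\tau\ge\tau_1\}$ such that:
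\begin{enumerate}
\item $\Omega^2g$ and $A-A_0$ extend to $[\tau_1,\infty)\times\overline\Sigma$, as a Lorentzian metric and a $1$-form. The tensors $\Omega^2(g-g_0)$, $A-A_0$ and $F-F_0$ are $C^k$ there, and their derivatives of order at most $k$ are $O(\tau^{-k})$.
\item Each $\mathcal H^+_i$ is null, with affine parameter $u$. The induced metric is $M_i^2\lambda_i^2e^{\sigma_i}$, where $\lambda_i\to1$ as $u\to\infty$. The pullback of $A-A_0$ is $\alpha_i$.
\item $\mathcal I^+$ is null and future complete. In Cartesian components, with $\sigma_\infty,\alpha_\infty$ regarded as tensors on $\R^3$ tangent to the unit sphere,
\[
g-g_0=r^{-1}\sigma_\infty(u,\theta)+O(r^{-2}),\qquad A-A_0=r^{-1}\alpha_\infty(u,\theta)+O(r^{-2}).
\]
\item Every interior point lies in the past of $\mathcal I^+$. Thus the $\mathcal H_i^+$ form the event horizon.
\end{enumerate}
If $\|\mathfrak d\|_p<\infty$ for all $p$, there is one solution for which these statements hold for all $k$.
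\end{theorem}

For example, if $\sigma_i=u^{-p}\sigma(\theta)$ with $\sigma\ne0$, then the shear of $\mathcal H_i^+$ decays exactly like $u^{-p-1}$ in the affine parameter.

\begin{theorem}\label{linear}
Let $\phi$ be a smooth solution of the linearisation of \eqref{EM} at an MP solution, with compact support in each slab $\{|t|\le T\}$. After addition of a pure gauge solution, each derivative of $\phi$ is bounded on $\{t\ge1\}$ by a power of $t$.
\end{theorem}

\section{Overview of techniques and key ideas}\label{ideas}

Near a degenerate horizon $t\sim\tau+x^{-1}$. A correction that decays like a large power of $t$ therefore vanishes to high order at the horizons, as well as at $\mathcal I^+$. Once the equations are solved to high order at the boundary, it suffices to invert their linearisation with the loss of \emph{some} power of $t$. We need no decay estimate, and the nature of trapping plays no role. The inversion has three parts.

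\paragraph{A polynomial bound on the background.}
The canonical energy is non-negative, but it is degenerate and is available only when the constraints hold. The balance between gravitational and electric forces makes a certain algebraic gauge nilpotent. This gives a differential operator $Z$ with $ZG=\p_t^3$, where $G$ generates gauge transformations. The operator $Y=\p_t^3-GZ$ is then gauge invariant, and $Y^*$ produces conserved sources. The Cauchy--Schwarz inequality for the canonical energy bounds $Y\phi$. What remains is governed by scalar wave equations, because the coordinates are harmonic.

\paragraph{Recovering derivatives.}
The preceding argument loses derivatives. At top order, however, the gauge violation, the quantity $Y\phi$ and the gauge part $Z\phi$ satisfy a triangular system of energy estimates. This system is stable under quasilinear perturbations.

\paragraph{The ends.}
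The approximate solution converges in $\tau$, but not in $t$. It is therefore a small perturbation only away from the boundary, say where $\tau\ge\sqrt t$. Near the boundary we use a different estimate, on $\R\times\mathbb H^3$. Applied in succession, the two estimates replace a source supported in $\{t\le T\}$ by one supported in $\{t\le C\sqrt T\}$. Iterating this costs only a power of $T$.

\section{The linearised equations}\label{struct}

\subsection{Gauge fixing}

Perturbations $\phi=(h,a)$ are sections of $V=\mathrm{Sym}^2T^*\oplus T^*$. Gauge parameters $(\xi,\omega)$ are sections of $W=T^*\oplus\R$. We use the indefinite fibre metrics
\[
\langle\phi,\phi\rangle=\tfrac12\big(|h|^2-\tfrac12(\tr h)^2\big)+4|a|^2,\qquad
\langle(\xi,\omega),(\xi,\omega)\rangle=|\xi|^2+4\omega^2 .
\]
The integrated pairing is $(\cdot,\cdot)$, and $*$ denotes the formal adjoint. For $\Phi=(g,A)$, set
\[
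\cE(\Phi)=(-2\mathrm{Ric}+4\mathbf T,\ \nabla^aF_{ab}),\qquad
G_\Phi(\xi,\omega)=(\mathcal L_\xi g,\ \iota_\xi F+d\omega).
\]
With the pairings defined by $g$, $\cE$ is the gradient of the action $\int(\mathrm{Scal}-F_{ab}F^{ab})$. Invariance of the action gives the Bianchi identity $G_\Phi^*\cE(\Phi)=0$.

All other pairings, and the connection $\nabla$, now refer to $g_0$. Let $E=D\cE(\Phi_0)$ and $G=G_{\Phi_0}$. Then $E^*=E$ and $EG=0$. The principal part of $E$ is that of $\square+GG^*$.

For a function $\kappa$, define
\[
C_g\phi=-\Big(g^{bc}\big(\nabla_bh_{ca}-\tfrac12\nabla_ah_{bc}\big),\ g^{bc}\nabla_ba_c\Big)-(1-\kappa)\big((h^{bc}\nabla_b\nabla_cy^\mu)\p_\mu,\ 0\big),\qquad C=C_{g_0}.
\]
We consider two choices.
\begin{itemize}
\item The \emph{harmonic gauge} is $\kappa=0$. It is stationary but singular at the horizons.
\item The \emph{regular gauge} is $\kappa=\chi(U/c_0\rho)$ on $\cD$. We take $c_0$ so small that $\kappa=1$ on $\{ux\le2\}$ in the horizon ends, for large $u$. In the end at infinity, $\kappa=0$ for large $t$.
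\end{itemize}
In both cases $C-G^*$ has order zero. Hence
\[
L=E-C^*C,\qquad P=-CG
\]
have principal part $\square$, and
\begin{equation}\label{inter}
L^*=L,\qquad LG=C^*P,\qquad G^*L=P^*C.
\end{equation}
When $\kappa=0$, the vector part of $C\phi$ is the linearisation of $\square_gy^\mu$. Since $\square y^\mu=0$, we obtain
\begin{equation}\label{P}
P(\xi,\omega)=\Big(\big(\square\xi^\mu-2\kappa\nabla^b\xi^c\,\nabla_b\nabla_cy^\mu\big)\p_\mu,\ \ \square\omega+\dv(\iota_\xi F_0)\Big),
\end{equation}
where $\square$ acts on each $\xi^\mu$ as a scalar.

\subsection{A gauge-invariant quantity}

\begin{lemma}\label{Z}
There are stationary operators $\Pi$ and $Z$, of orders $0$ and $2$, such that $Y=\p_t^3-GZ$ satisfies
\[
ZG=\p_t^3,\qquad YG=0,\qquad \Pi Y=0.
\]
On $\ker\Pi$, the fibre metric is positive definite up to a multiple of $(\tr h)^2$. For sections $\phi=(h,a)$ of $\ker\Pi$, the quantity $\p_t\tr h$ is a linear combination of $C\phi$ and $\phi$ with tempered coefficients.
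\end{lemma}

\begin{proof}
Use $(\tilde\omega,\xi^i,\xi^0)$ as components on $W$, where $\tilde\omega=\omega-U^{-1}\xi^0$. If $(h,a)=G(\xi,\omega)$, then $a=\mathcal L_\xi A_0+d\tilde\omega$, and direct computation gives
\begin{align*}
a_0+\tfrac12Uh_{00}&=\p_t\tilde\omega,\\
U^{-2}(h_{0i}+U^{-1}a_i)&=\p_t\xi^i+U^{-3}\p_i\tilde\omega,\\
-\tfrac12U^2h_{00}&=\p_t\xi^0-\xi^i\p_i\log U .
\end{align*}
Define $\Pi$ by the left-hand sides. Then $\Pi G=\p_t+\mathcal N$, where $\mathcal N^3=0$ and both $\mathcal N$ and $\mathcal N^2$ have order one. The operator $Z=(\p_t^2-\p_t\mathcal N+\mathcal N^2)\Pi$ gives the three identities.

In the orthonormal frame $e_0=U\p_t$, $e_i=U^{-1}\p_i$, the bundle $\ker\Pi$ is given by $h_{00}=a_0=0$ and $h_{0i}=-a_i$. On it,
\[
\langle\phi,\phi\rangle=\tfrac12\sum h_{ij}^2+3\sum a_i^2-\tfrac14(\tr h)^2 .
\]
Up to terms of order zero, the $e_0$ component of $C\phi$ is $\frac12e_0\tr h+\sum e_ia_i$, and its scalar component is $-\sum e_ia_i$. Adding these proves the last claim.
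\end{proof}

\subsection{Positivity of the canonical energy}

Take $\kappa=0$, and let $L_+^{-1}$ and $L_-^{-1}$ be the forward and backward Green operators on $\R\times\Sigma$. A source $j$ is \emph{conserved} if $G^*j=0$.

\begin{proposition}\label{pos}
On smooth, compactly supported, conserved sources, the form
\[
b(j,j')=\big(\p_t(L_-^{-1}-L_+^{-1})j,\ j'\big)
\]
is symmetric and non-negative.
\end{proposition}

\begin{proof}
Symmetry follows from $(L_+^{-1})^*=L_-^{-1}$. Let $\phi=L_+^{-1}j$. By \eqref{inter}, $P^*C\phi=0$, so $C\phi=0$ and $E\phi=j$. Let $\mathscr H$ be the Noether energy of the quadratic action $\frac12(E\phi,\phi)$. The energy identity gives
\[
b(j,j)=-2(\p_t\phi,j)=2\mathscr H[\phi],
\]
where $\mathscr H$ is evaluated after the source has vanished. It remains to show that $\mathscr H\ge0$ for spatially compactly supported solutions of $E\phi=0$.

For such solutions, $\mathscr H$ is the quadratic Taylor coefficient of the ADM Hamiltonian; compare \cite{HW,Ke}. The perturbations of the lapse, the shift and the electric potential multiply the linearised constraints, so they drop out. Writing $\mathsf g_0=U^2|dy|^2$, we have
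\begin{equation}\label{ham}
\mathscr H=\int_\Sigma U^{-1}\big(|\mathsf k|^2-(\tr\mathsf k)^2+2|\mathsf B|^2\big)\,d\mu_{\mathsf g_0}+\mathscr U .
\end{equation}
Here $\mathsf k$ and $\mathsf B$ are the linearised second fundamental form and magnetic field. The term $\mathscr U$ is the coefficient of $\epsilon^2$ in the integral of
\[
U^{-1}\big(2|\mathsf E|_{\mathsf g}^2-\mathrm{Scal}_{\mathsf g}\big)\,d\mu_{\mathsf g},
\]
where the spatial metric $\mathsf g$ and the divergence-free electric density $\mathsf E\,d\mu_{\mathsf g}$ depend affinely on $\epsilon$. The linearised Hamiltonian constraint says that the coefficient of $\epsilon$ in this density vanishes.

\emph{Step 1: $\mathscr U\ge0$.} Write $\mathsf g=U^2\bar g$ and $\mathsf E=U^{-3}\bar{\mathsf E}$, with $\bar g=|dy|^2+\epsilon\eta$. Then $\dv_{\bar g}\bar{\mathsf E}=0$. Choose the sign of $\mathsf E$ so that $\bar{\mathsf E}=-\nabla U$ at $\epsilon=0$. Set $X=U^{-1}(\bar{\mathsf E}+\nabla_{\bar g}U)$, so that $X=\epsilon X_1+O(\epsilon^2)$ has compact support in $\Sigma$. The identity
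\[
U^2\,\mathrm{Scal}_{\mathsf g}=\mathrm{Scal}_{\bar g}-4U^{-1}\Delta_{\bar g}U+2U^{-2}|\nabla U|_{\bar g}^2
\]
shows that the density above equals
\[
\big(-\mathrm{Scal}_{\bar g}+4\dv_{\bar g}X+2|X|_{\bar g}^2\big)\,d\mu_{\bar g}.
\]
Extend $\eta$ and $X_1$ by zero to $\R^3$. Let $\hat\eta_\perp(\zeta)$ be the restriction of the unitary Fourier transform $\hat\eta(\zeta)$ to the plane $\zeta^\perp$. The second variation of total scalar curvature at the flat metric gives
\[
\mathscr U=\int_{\R^3}\Big(\tfrac14|\zeta|^2\big(|\hat\eta_\perp|^2-|\tr\hat\eta_\perp|^2\big)+2|\hat X_1|^2\Big)d\zeta .
\]
The linearised constraint is $\p_i\p_j\eta_{ij}-\Delta\tr\eta=4\dv X_1$. It implies $|\zeta||\tr\hat\eta_\perp|\le4|\hat X_1|$. Since $|\hat\eta_\perp|^2\ge\frac12|\tr\hat\eta_\perp|^2$, the integrand is non-negative.

\emph{Step 2: removing $\tr\mathsf k$.} The energy is conserved. It is therefore invariant under spatially compactly supported gauge transformations, since these can be cut off in time. For $\beta\in C_c^\infty(\Sigma)$, the vector field $\beta\p_t$ changes $\tr\mathsf k$ by $\pm U\dv_{\mathsf g_0}(U^{-2}\nabla\beta)$.

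These changes are dense in $L^2(U^{-1}d\mu_{\mathsf g_0})$. Indeed, a function $w$ orthogonal to all of them solves $\dv_{\mathsf g_0}(U^{-2}\nabla w)=0$. As $\mathsf g_0$ is complete, there are compactly supported cutoffs $\chi_l\to1$ with $|\nabla\chi_l|\le1/l$. Since $U\ge1$,
\[
\int U^{-2}\chi_l^2|\nabla w|^2\,d\mu_{\mathsf g_0}\le4l^{-2}\int U^{-1}w^2\,d\mu_{\mathsf g_0}\longrightarrow0 .
\]
So $w$ is constant, and it vanishes because the measure is infinite. Thus the only negative term in \eqref{ham} can be made arbitrarily small without changing $\mathscr H$.
\end{proof}

\section{Backwards estimates on the background}\label{back}

In this section we work with sections of compact support in $\cD$. They need not vanish at $t=1$. For a symmetric array $\gamma^{\mu\nu}$, a subscript $\gamma$ on an operator means that the scalar term $\gamma\p^2=\gamma^{\mu\nu}\p_\mu\p_\nu$ is added. In proving a priori estimates we may assume that everything is smooth.

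\subsection{The gauge operators}

\begin{lemma}\label{Pest}
Let $l\ge1$, $m\ge\max(l,4)$ and $B\ge0$. In either gauge there are $N,K,\epsilon>0$ such that, if $\|\gamma\|_{m,K}\le\epsilon$, then
\[
\|\psi\|_{l,B}\lesssim\|P_\gamma\psi\|_{l-1,B+N},\qquad
\|\psi\|_{l,B}\lesssim\|(P^*)_\gamma\psi\|_{l-1,B+N}.
\]
\end{lemma}

\begin{proof}
Let $X=(\p_t,U^{-2}\p_i)$, and let $|\cdot|_2$ be the norm of $L^2(U^4dt\,dy)$. For a scalar $\psi$, multiply $U^2\square\psi=-U^4\p_t^2\psi+\Delta\psi$ by $\rho^{2\beta+1}\p_t\psi$ and integrate. The boundary term at $t=1$ has a good sign. Using $U^{-2}|\nabla_y\rho|\le\frac12$ and Hardy's inequality in $t$, we get for $\beta\ge1$
\begin{equation}\label{scalar}
\beta|\rho^\beta X\psi|_2+\beta^2|\rho^{\beta-1}\psi|_2\le6|\rho^{\beta+1}U^{-2}\square\psi|_2 .
\end{equation}
Adding $\gamma\p^2$ produces terms bounded by $\rho^N(|\gamma|+|\p\gamma|)$ times the positive terms of the identity. These are absorbed.

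On the support of $\kappa$ we have $U\sim\rho$. In the frame $e_\mu=UX_\mu$, the connection coefficients, the tensor $(\nabla\nabla y^\mu)\p_\mu$ and $\kappa$ are bounded together with their first derivatives. Let $\hat\xi=(U^{-1}\xi^0,U\xi^i)$ be the frame components of $\xi$. The frame components of the $\kappa$ term in $U^{-2}P$ are then
\[
O(\rho^{-1}|X\hat\xi|+\rho^{-2}|\hat\xi|).
\]
Apply \eqref{scalar} to $\xi^0$ with exponent $\beta-1$ and to $\xi^i$ with exponent $\beta+1$. For large $\beta$, the $\kappa$ term is absorbed. We then estimate $\omega$ from \eqref{P}. For $P^*$, we first estimate the scalar component, which decouples. We then treat the lower-index components $\xi_0$ and $\xi_i$ with exponents $\beta+1$ and $\beta-1$. This proves the case $l=1$.

For $l>1$, commute with $\p_t^{l-1}$. The principal part of $P$ is stationary, so $[P,\p_t^{l-1}]$ has order $l-1$. It is controlled by induction, with a larger weight. The equation and \eqref{ell} recover the remaining spatial derivatives. The terms involving $\gamma$ are absorbed by \eqref{moser}. The same argument applies to $P^*$.
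\end{proof}

\subsection{An estimate with loss of derivatives}

The operators $L$, $P$, $P^*$ and $\p_t$ are bijections on smooth sections of compact support in $\cD$. Their inverses, obtained by solving backwards, preserve the condition of being supported in $\{\rho\le T\}$.

Call an operator $\mathcal A$ that preserves these support conditions \emph{tempered} if for every $l$ there are $d,N$ such that
\[
\|\mathcal Af\|_{l,0}\lesssim T^N\|f\|_{d,0}\qquad\text{whenever }\operatorname{supp}f\subset\{\rho\le T\}.
\]
Call it \emph{weakly tempered} if, for some $d,N$ and all such $f$,
\[
|(\mathcal Af,f')|\lesssim T^N\|f\|_{d,0}\|f'\|_{d,0}\qquad\text{for all }f'\in C_c^\infty(\{t>1,\ \rho<T\}).
\]
The operator $\p_t^{-1}$ is tempered. By Lemma \ref{Pest}, so are $P^{-1}$ and $(P^*)^{-1}$.

\begin{proposition}\label{lossy}
In either gauge, $L^{-1}$ is tempered. Consequently there are $d,N$ such that $\|\phi\|_{0,B}\lesssim\|L\phi\|_{d,B+N}$ for every $B\ge0$.
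\end{proposition}

\begin{proof}
\emph{Step 1: an identity.} Define the tempered operators
\[
Q=1+GP^{-1}C,\qquad Q'=1+C^*(P^*)^{-1}G^* .
\]
They satisfy $QG=0$, $CQ=0$ and $G^*Q'=0$. By \eqref{inter}, $L^{-1}C^*=GP^{-1}$ and $CL^{-1}Q'=0$. By Lemma \ref{Z}, $Q=Q\p_t^{-3}Y$ and $Q'=-Y^*\p_t^{-3}Q'$. Therefore
\begin{equation}\label{resolvent}
L^{-1}=-Q\p_t^{-3}\mathcal K\p_t^{-3}Q'-GP^{-1}(P^*)^{-1}G^*,\qquad \mathcal K=YL^{-1}Y^* .
\end{equation}
The operator $\mathcal K$ does not depend on the gauge. Indeed, $j=Y^*f$ is conserved, so $\phi=L^{-1}j$ solves $E\phi=j$. If $\tilde L,\tilde Q$ belong to the other gauge, then $\tilde L^{-1}j=\tilde Q\phi$, and $Y\tilde Q=Y$.

\emph{Step 2: $\p_t\mathcal K$ is weakly tempered.} Use the harmonic gauge, and extend $f$ slightly to the past of $t=1$. We must bound $(\p_tL_-^{-1}Y^*f,Y^*f')$. In the region $\rho\lesssim T$, the coefficients of $L$ are bounded by a power of $T$. For large $N_0$, the ordinary energy estimate on time intervals of length $O(T^{-N_0})$ therefore has a bounded Gr\"onwall factor.

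Split $f$ and $f'$ by a partition of unity in $t$ at this scale. There are polynomially many pieces. Applying $Y^*$ to them gives conserved sources $j_a$ and $j'_c$. The short-time estimate gives
\[
b(j_a,j_a)\lesssim T^N\|f\|_{3,0}^2,\qquad b(j_c',j_c')\lesssim T^N\|f'\|_{3,0}^2 .
\]
It also bounds $(\p_tL_-^{-1}j_a,j'_c)$ when the two time intervals overlap. If $j_c'$ is supported later than $j_a$, this pairing vanishes. If it is supported earlier, the pairing equals $b(j_a,j'_c)$, which is bounded by Proposition \ref{pos} and the Cauchy--Schwarz inequality. Summing proves the claim.

\emph{Step 3: $L^{-1}$ is tempered in the harmonic gauge.} The transpose of $Q\p_t^{-4}$ involves only differential operators and the forward inverses of $\p_t$ and $P^*$. By time reversal and Lemma \ref{Pest}, it obeys polynomial bounds on $\{\rho\le2T\}$. Hence \eqref{resolvent} shows that $L^{-1}$ is weakly tempered.

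By stationarity, we may extend $f$ and use this bound on $\{t>0\}$. Since $L$ commutes with $\p_t$, every time derivative of $\phi=L^{-1}f$ is polynomially bounded in one fixed negative Sobolev space. The equation can be written as
\[
(\p_t^2+\Delta)\phi=(1+U^4)\p_t^2\phi+D_1\phi+U^2f,
\]
with $D_1$ stationary and of first order. Interior elliptic regularity gains one derivative at the cost of two time derivatives and a power of $T$. Iterating gives all positive Sobolev norms on $\{t\ge1\}$.

It follows that $\mathcal K$ is tempered. By \eqref{resolvent}, so is $L^{-1}$ in the regular gauge. The weighted estimate follows by decomposing the source dyadically in $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Use the harmonic gauge. Solve $P\Xi=C\phi$ with zero data at $t=0$, and replace $\phi$ by $\phi+G\Xi$. Then $L\phi=0$, so $\chi(t)\phi$ is the forward solution for a fixed compactly supported source. The map $t\mapsto T-t$, $A\mapsto-A$ preserves the background. It turns $\chi\phi$ into a backward solution with source in $\{\rho\lesssim T\}$. Apply Proposition \ref{lossy} and \eqref{sob}.
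\end{proof}

\subsection{Recovering the top-order derivatives}

A \emph{perturbation} is an operator $\cS=\gamma^{\mu\nu}\p_\mu\p_\nu+S^\mu\p_\mu+S$ with scalar principal part. We write $\|\cS\|_{m,K}$ for the sum of the norms of its coefficients. From now on we use the regular gauge.

\begin{proposition}\label{bulk}
There is $m_0$ such that, for every $m\ge m_0$, there are $N,K,\epsilon>0$ with the following property. If $\cL_0\in\{L,P^*\}$ and $\|\cS\|_{m,K}\le\epsilon$, then
\[
\|\phi\|_{m,0}\lesssim\|(\cL_0+\cS)\phi\|_{m-1,N}
\]
for all $\phi$ of compact support in $\cD$.
\end{proposition}

\begin{proof}
The lower-order terms of $\cS$ can be absorbed at the end by \eqref{moser}, so let $\cS=\gamma\p^2$. The case of $P^*$ is Lemma \ref{Pest}. For $L$, take $m_0=\max(6,d+2)$ and set
\[
f=L_\gamma\phi,\qquad \ft=\|\phi\|_{m,0},\qquad
\fe=\|f\|_{m-1,N}+\|\phi\|_{m-1,N}+\|\gamma\|_{m,K}\,\ft .
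\]
The exponents $N,K$ will be increased finitely many times. We write $\psi\in\fe_l$ if, for any given $B$, we have $\|\psi\|_{l,B}\lesssim\fe$ once $N,K$ are large enough. Let $D_j$ denote any differential operator of order $j$ with tempered coefficients. By \eqref{moser},
\[
L\phi\in\fe_{m-2},\qquad [\gamma\p^2,D_j]\phi\in\fe_{m-1-j}.
\]
Since $L$ has scalar principal part, it follows that $\square D_j\phi\in\fe_{m-2-j}$ for $j\le m-2$. In particular,
\begin{equation}\label{PZ}
PZ\phi\in\fe_{m-4}.
\end{equation}
Together with \eqref{ell}, this also lets us exchange pairs of spatial derivatives for $\p_t^2$:
\begin{equation}\label{trade}
\|D_j\phi\|_{m-j,B}\lesssim\|\p\,\p_t^{m-j-1}D_j\phi\|_{0,B+N}+\fe\qquad(j\le m-1).
\end{equation}

\emph{Step 1: the gauge violation.} By \eqref{inter},
\[
(P^*)_\gamma C\phi=G^*f+(\gamma\p^2C-G^*\gamma\p^2)\phi\in\fe_{m-2},
\]
because $C-G^*$ has order zero. Lemma \ref{Pest} gives $C\phi\in\fe_{m-1}$. With \eqref{PZ}, this implies
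\begin{equation}\label{CY}
CY\phi=C\p_t^3\phi+PZ\phi\in\fe_{m-4}.
\end{equation}

\emph{Step 2: the gauge-invariant part.} We claim that, for every $B$,
\begin{equation}\label{Yest}
\|Y\phi\|_{m-3,B}^2\lesssim\fe(\ft+\fe).
\end{equation}
Put
\[
\Xi=\p_t^{m-4}Z\phi,\qquad \Psi=\p_t^{m-4}Y\phi=\p_t^{m-1}\phi-G\Xi,\qquad \Theta=P_\gamma\Xi .
\]
Then $\Psi,\Theta\in\fe_0$. Commuting $P_\gamma$ through $\p_t^{m-4}Z$ shows that, for some $N$,
\[
\|\p\Theta\|_{0,-N}+\|\p\Psi\|_{0,-N}\lesssim\ft+\fe .
\]
Since the principal part of $L$ is stationary, $L_\gamma\p_t^{m-1}\phi\in\fe_0$. The identity $LG=C^*P$, the bound \eqref{CY} and the last statement of Lemma \ref{Z} now give
\begin{equation}\label{Psi}
L_\gamma\Psi+C^*\Theta\in\fe_0,\qquad C\Psi\in\fe_0,\qquad \p\tr\Psi\in\fe_0 .
\end{equation}
Here $\tr\Psi$ is the trace of the tensor component of $\Psi$.

Write $L=\nabla^a\nabla_a+2\Gamma^a\nabla_a+D_0$. Since $L^*=L$, each $\Gamma^a$ is skew for the fibre metric. Thus $\mathsf D=\nabla+\Gamma$ is a metric connection, and $L=\mathsf D^a\mathsf D_a+D_0'$. Raise indices with $g_0^{-1}+\gamma$, and define
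\[
J^a=\langle\mathsf D^a\Psi,\mathsf D_t\Psi\rangle-\tfrac12(\p_t)^a\langle\mathsf D^b\Psi,\mathsf D_b\Psi\rangle .
\]
Since $\p_t$ is Killing for $g_0$,
\[
\dv J=\langle L_\gamma\Psi,\mathsf D_t\Psi\rangle+O\Big(\rho^N\big(|\Psi|+(|\gamma|+|\p\gamma|)|\p\Psi|\big)\big(|\p\Psi|+|\Psi|\big)\Big).
\]
Multiply by $\varpi=(t-1)\rho^B$ and integrate over $\cD$. There is no boundary term. The gradient of $\varpi$ is timelike, and $\mathsf D_a\Psi$ lies in $\ker\Pi$ up to terms of order zero in $\Psi$. Lemma \ref{Z} therefore gives
\[
-J(d\varpi)\ge c\rho^{B-N}|\p\Psi|^2-C'\rho^{B+N}\big(|\p\tr\Psi|^2+|\Psi|^2\big),
\]
with $c>0$ and $N$ independent of $B$.

By \eqref{Psi} and Cauchy--Schwarz, with all weights placed on the factor in $\fe_0$, every error term is $O(\fe(\ft+\fe))$ except possibly the one containing $C^*\Theta$. For that term, integrate by parts twice, using $\varpi|_{t=1}=0$:
\[
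(C^*\Theta,\varpi\mathsf D_t\Psi)=(\varpi\Theta,\p_tC\Psi)+O(\fe(\ft+\fe))=-(\p_t(\varpi\Theta),C\Psi)+O(\fe(\ft+\fe)).
\]
This is also $O(\fe(\ft+\fe))$, because $C\Psi\in\fe_0$. As $B$ is arbitrary, \eqref{trade} gives \eqref{Yest}.

\emph{Step 3: the gauge part.} The operator $\mathcal T=PZ-ZL$ has order three. Since $ZC^*=\p_t^3+D_2$,
\[
\mathcal TG=P\p_t^3-ZC^*P=[P,\p_t^3]-D_2P .
\]
The commutator has order three. By \eqref{PZ}, it follows that $\mathcal TGZ\phi\in\fe_{m-6}$. Also $L_\gamma\p_t^3\phi\in\fe_{m-4}$. Using $\p_t^3\phi=Y\phi+GZ\phi$, we conclude that
\[
P_\gamma\p_t^3Z\phi-\mathcal TY\phi\in\fe_{m-6}.
\]
Lemma \ref{Pest} with $l=m-5$, followed by \eqref{trade}, yields
\[
\|Z\phi\|_{m-2,B}\lesssim\|Y\phi\|_{m-3,B+N}+\fe .
\]

\emph{Step 4: conclusion.} Use $\p_t^3\phi=Y\phi+GZ\phi$ again, and \eqref{trade} with $j=0$. This gives $\ft^2\lesssim\fe(\ft+\fe)$, and hence $\ft\lesssim\fe$. For small $\gamma$, \eqref{interp} then implies
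\[
\ft\lesssim\|f\|_{m-1,N}+\|\phi\|_{0,N}.
\]
Finally, Proposition \ref{lossy} and $d+2\le m$ give $\|\phi\|_{0,N}\lesssim\|f\|_{m-1,N'}+\|\gamma\|_{m,K}\ft$ for suitable $N',K$. The last term is absorbed.
\end{proof}

\section{The approximate solution}\label{approx}

\subsection{Transport equations at the boundary}

In this section we use components in $(u,x,\theta)$ near the horizons and Cartesian components near infinity. We give $\kappa$ its boundary value, which is $1$ at a horizon and $0$ at infinity.

Call $\Phi=\Phi_0+(h,a)$ \emph{admissible} if $(h,a)$ is supported in the ends, is defined for large $u$, and has the following form:
\begin{align*}
h&=\cO\,d\theta\,d\theta+x\cO\,du\,d\theta+x^2\cO,\qquad a=\cO&&\text{near }\mathcal H_i^+,\\
(h,a)&=x(\sigma_\infty,\alpha_\infty)+x^2\cO&&\text{near }\mathcal I^+ .
\end{align*}
The terms $x^2\cO$ may have arbitrary components. In every end, the inverse of $\Omega^2g$ then differs from \eqref{inv} by
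\begin{equation}\label{invp}
\delta\breve g^{uu},\ \delta\breve g^{uA},\ \delta\breve g^{AB}\in\cO,\qquad
\delta\breve g^{ux},\ \delta\breve g^{xA}\in x\cO,\qquad \delta\breve g^{xx}\in x^2\cO .
\end{equation}
At infinity this uses that $\sigma_\infty$ is tangent to the spheres. Associated with $\Phi$ are the operators
\begin{equation}\label{ops}
L_\Phi=D\cE(\Phi)-C^*C_g,\qquad P^*_\Phi=-G_\Phi^*C^* .
\end{equation}
Both have principal part $g^{\mu\nu}\p_\mu\p_\nu$. They reduce to $L$ and $P^*$ when $\Phi=\Phi_0$.

\begin{lemma}\label{transport}
Let $\Phi$ be admissible and let $\cL$ be either operator in \eqref{ops}.
\begin{enumerate}
\item Near a horizon, use $(\log u,ux,\theta)$ as coordinates, also for tensor components. On $\{ux\le2\}$, the coefficients of $\cL$ are bounded together with their derivatives, up to an order that tends to infinity with $p$. Near infinity, the lower-order Cartesian coefficients of $\cL$ are $O(x^2)+x\cO$.
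\item For $\mathsf a(u,\theta)\in\cO$,
\[
\cL(x^j\mathsf a)=x^{j-1}(\mathcal T_j\mathsf a+x\cO)\ \text{ near }\mathcal H_i^+,\qquad
\cL(x^j\mathsf a)=x^{j+1}(\mathcal T_j\mathsf a+x\cO)\ \text{ near }\mathcal I^+ .
\]
Here $\mathcal T_j$ is an ordinary differential operator in $u$. For $j\ge1$ at a horizon and $j\ge2$ at infinity, the equation $\mathcal T_j\mathsf a=\mathsf f\in\cO$ has a unique solution in $\cO$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\ell=\log u$ and $\nu=ux$. Then $x\,du=\nu\,d\ell$ and $dx=u^{-1}(d\nu-\nu\,d\ell)$. By \eqref{gnc},
\[
\Omega^2g_0=2\,d\ell\,d\nu-(2\nu+\nu^2)d\ell^2+\mathring g+O(u^{-1}).
\]
Since $(F_0)_{uA}=O(x)$, the form $F_0$ is also bounded in these coordinates. The same bounds hold for all derivatives, and $\Phi-\Phi_0$ decays rapidly. For $\kappa=1$, the operator $\cL$ is built covariantly from $g_0,F_0,g,F$. This proves the first claim at a horizon. At infinity, it follows because the Christoffel symbols of $g_0$ and the components of $F_0$ are $O(x^2)$.

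At a horizon, $g^{\nu\nu}$ and $g^{\nu A}$ vanish at $\nu=0$. Thus, in the rescaled components, $\mathcal T_j$ is a nonzero multiple of $\p_\ell$ plus a bounded matrix. Its fundamental solution and the inverse grow at most exponentially in $\ell$, that is, polynomially in $u$. The same holds for their derivatives. Integration from $u=\infty$ gives existence and uniqueness in $\cO$.

At infinity, $g^{-1}(du,du)=O(x^2)$, $g^{-1}(du,dx)=x^2+O(x^3)$ and $g^{\mu\nu}\p_\mu\p_\nu u=-2x+O(x^2)$. Hence
\begin{equation}\label{Tinf}
\mathcal T_j=\big(2(j-1)+\cO\big)\p_u+\cO .
\end{equation}
The $\cO$ terms are independent of $j$, and they vanish for the background operator. For large $u$ and $j\ge2$, we again integrate from $u=\infty$.
\end{proof}

\subsection{Solving to high order}

\begin{proposition}\label{formal}
For every $J$, if $p$ is sufficiently large and $\|\mathfrak d\|_p<\infty$, there is an admissible $\Phi_1$ with $\cE(\Phi_1)\in x^J\cO$ in every end. It induces the data as in Theorem \ref{main}(2),(3). If $\|\mathfrak d\|_p<\infty$ for all $p$, one $\Phi_1$ works for all $J$.
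\end{proposition}

\begin{proof}
For a nonzero null covector $\zeta$, let
\[
I_\zeta=\{(\zeta\otimes\xi+\xi\otimes\zeta,\ \omega\zeta)\}\subset V .
\]
This is the space of elements whose restriction to $\ker\zeta$ vanishes. It is also the image of the principal symbol of $D\cE$ at $\zeta$. Indeed, that symbol is the symbol of $G_\Phi G_\Phi^*$, and the symbol of $G_\Phi^*$ is onto.

\emph{Step 1: the leading order at a horizon.} We first seek $\Phi'$ with $\cE(\Phi')\in x\cO$. Take a metric in Gaussian null form,
\[
2M_i^2\,du\,dx+O(x^2)\,du^2+2x\beta_A\,du\,d\theta^A+\slashed g_{AB}\,d\theta^Ad\theta^B .
\]
On $x=0$, prescribe $\slashed g=M_i^2\lambda^2e^{\sigma_i}$, and let $A-A_0$ pull back to $\alpha_i$. Write $\mu=\sqrt{\det\slashed g}$. The components of $\cE=0$ tangent to $\{x=0\}$ form the usual hierarchy; see \cite{MI} and \cite[Appendix A]{HIW} for the Ricci tensor in these coordinates.

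The $uu$ Einstein equation is
\[
\p_u^2\lambda=-\tfrac18|\p_ue^{\sigma_i}|_{e^{\sigma_i}}^2\,\lambda-M_i^{-2}\lambda^{-1}|\p_u\alpha_i|_{e^{\sigma_i}}^2 .
\]
For large $u$, it has a solution with $\lambda-1\in\cO$, obtained by contraction from $u=\infty$. The $u$ Maxwell equation then prescribes $\p_u(\mu F_{xu})$. Next, the $uA$ Einstein equation prescribes $\p_u(\mu\beta_A)$. In each case the right-hand side is already known and lies in $\cO$.

Finally, the $AB$ Einstein equations and the $A$ Maxwell equations form a linear system
\[
\p_u\mathsf v+\cO\,\mathsf v=\cO,
\]
where $\mathsf v$ is the deviation of $(\p_x\slashed g_{AB},F_{xA})$ from its background value. The matrix is linear in $\p_u\slashed g$ and $\p_u\alpha_i$. We solve all these equations from $u=\infty$, with the background values as limits.

Now $\cE|_{x=0}\in I_{dx}$, with coefficients in $\cO$. Adding $x^2\mathsf b$ changes $\cE|_{x=0}$ by twice the principal part, evaluated at $dx$, applied to $\mathsf b$. A suitable $\mathsf b\in\cO$ therefore removes this error.

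\emph{Step 2: the leading order at infinity.} We seek $\Phi'$ with $\cE(\Phi')\in x^3\cO$. Let $\phi=x(\sigma_\infty,\alpha_\infty)$ and $\zeta=dt-dr$. The background version of \eqref{Tinf}, with $j=1$, gives $L\phi\in x^3\cO$. As the data are transverse and trace-free, $C\phi\in x^2\cO$. Thus $E\phi=L\phi+C^*C\phi$ lies in $x^2\cO$, with leading coefficient in $I_\zeta$.

At order $x^2$, the quadratic terms of $\cE$ are those of a transverse plane wave in Minkowski space. They are multiples of $(\zeta\otimes\zeta,0)\in I_\zeta$. Adding $x^2\mathsf b$ changes the $x^2$ coefficient by the principal part at $\zeta$ applied to $\p_u^2\mathsf b$. Two integrations from $u=\infty$ give $\mathsf b\in\cO$ that removes it.

\emph{Step 3: higher orders.} Let $\Phi=(g,A)=\Phi'+\phi$, with $\phi=\sum_{j\ge2}x^j\phi_j$, and consider
\[
\cE(\Phi)-C^*w,\qquad w=C_g\phi .
\]
Adding $x^j\phi_j$ changes this expression by $L_{\Phi'}(x^j\phi_j)$, up to $x^j\cO$ at a horizon and up to $x^{j+2}\cO$ at infinity. By Lemma \ref{transport}, we can choose the $\phi_j\in\cO$ successively so that it vanishes to any given order.

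The Bianchi identity shows that $P_\Phi^*w$ then vanishes to that order, less one. We have $w\in x\cO$ at a horizon and $w\in x^2\cO$ at infinity. The uniqueness statement of Lemma \ref{transport} shows successively that the Taylor coefficients of $w$ vanish. Hence $\cE(\Phi)$ vanishes to any given order.

We cut off $\Phi-\Phi_0$ at a fixed small $x$ in each end. If all norms of $\mathfrak d$ are finite, then all $\phi_j$ are rapidly decaying on a common half-line, and we sum the series by Borel's lemma.
\end{proof}

\section{Backwards estimates around the approximate solution}\label{dyn}

Fix $\Phi_1$ and return to the regular gauge. By \eqref{inv} and \eqref{invp}, $dt$ and $d\tau$ are timelike for $g_1$ on $\cR$ when $\tau_0$ is large. The margins are bounded below by a negative power of $t$, so this persists under the small perturbations considered below.

\begin{proposition}\label{global}
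Let $\tau_0$ be sufficiently large in terms of $\Phi_1$. Let $m\ge m_0$, and let $p$ be sufficiently large in terms of $m$ and $J$. There are $N,K,\epsilon>0$ with the following property. If $\|\cS\|_{m,K}\le\epsilon$, then each of the operators $\cL=L_{\Phi_1}+\cS$ and $\cL=P^*_{\Phi_1}+\cS$ has a right inverse on $\cR$ such that
\begin{equation}\label{mainest}
\|\cL^{-1}f\|_{m,B}\lesssim_B\|f\|_{m-1,B+N}\qquad(B\ge0).
\end{equation}
If $f$ vanishes for $t\ge T$, so does $\cL^{-1}f$. If $\phi\in H^m_N$ and $\cL\phi\in H^{m-1}_N$, then $\phi=\cL^{-1}\cL\phi$.

The exponent $K$ depends only on $m$ and the background. The same is true of $N$ if $\tau_0$ is large in terms of both $m$ and $\Phi_1$.
\end{proposition}

\begin{proof}
Let $f$ be supported in $\{t\le T\}$. The set $\cR\cap\{t\le T\}$ is compact and has spacelike boundaries. So there is a unique compactly supported solution of $\cL\phi=f$, and it vanishes for $t\ge T$. We will prove
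\begin{equation}\label{poly}
\|\phi\|_{m,0}\lesssim T^N\|f\|_{m-1,0}.
\end{equation}
Dyadic decomposition of a general $f$ then gives \eqref{mainest} and the support property. The identity $\phi=\cL^{-1}\cL\phi$ follows, after increasing $N$, by applying it to $(1-\chi(t/T))\phi$ and letting $T\to\infty$.

In Steps 1 and 2, to \emph{reduce} $f$ means to find a compactly supported $\phi'$ such that
\[
\|\phi'\|_{m,0}+\|f-\cL\phi'\|_{m-1,0}\lesssim T^N\|f\|_{m-1,0},
\]
and then to replace $f$ by $f-\cL\phi'$. Constants denoted by $c_1$ may increase from line to line.

\emph{Step 1: a source in $\{t\le T\}$, with $T$ large, reduces to one in $\{t\le c_1T,\ \tau\le c_1\sqrt T\}$.}

Let $\cL_0$ be the corresponding background operator, and write $\cL=\cL_1+\cS$. On $\cD$, consider
\[
\cL_b=\cL_0+\chi(\tau/\sqrt t)\,\chi(t/t_1)\,(\cL_1-\cL_0)+\cS .
\]
The coefficients of $\cL_1-\cL_0$, and their derivatives of order at most $m$, are $O(t^N\tau^{-q})$. On the support of the cutoff this is $O(t^{N-q/2})$. For large $q$ and $t_1$, Proposition \ref{bulk} therefore applies to $\cL_b$.

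Extend $f$ to $\cD$, and solve $\cL_b\phi_b=f$ backwards. The gradient of $\rho$ remains timelike, so $\phi_b$ is supported in $\{\rho\lesssim T\}$. Take
\[
\phi'=\chi(\tau/2\sqrt t)\,\chi(t/2t_1)\,\phi_b .
\]
On its support $\cL_b=\cL$. The remainder is supported where $\tau\le2\sqrt t$ or $t\le2t_1$, as required. It obeys the stated bound because the commutator with a cutoff has order one.

\emph{Step 2: a source in $\{t\le T,\ \tau\le T'\}$ reduces to one in $\{t\le c_1T'\}$.}

In each end, compare with the Minkowski metric $x^{-2}(2\,du\,dx-x^2du^2+\mathring g)$ on the cone $u>0$. Define $s$ and $\mathsf d$ by
\[
\log u=s-\mathsf d,\qquad \log(u+2/x)=s+\mathsf d .
\]
After multiplication by $e^{-2s}$, this metric becomes $\mathfrak h=-ds^2+g_{\mathbb H^3}$, with $\mathsf d$ the hyperbolic distance from an origin. Its inverse is
\[
\mathfrak h^{-1}=(2+ux)\,ux\,\big(2\p_u\p_x+x^2\p_x^2+\mathring g^{-1}\big).
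\]
On $\{ux\le2\}$, the vector fields
\begin{equation}\label{frame}
u\p_u,\qquad x\p_x,\qquad \sqrt{ux}\,\p_A
\end{equation}
are uniformly equivalent to an orthonormal frame, and all their covariant derivatives are bounded.

Consider $\tilde\cL=(2+ux)\,ux\,\Omega^{-2}\cL$, acting on the components used in Lemma \ref{transport}(1). At a horizon, we obtain a global frame by identifying $\R\p_\nu\oplus T\s^2$ with $\R^3$. Two facts hold on $\{ux\le2\}$, in terms of \eqref{frame}.
\begin{itemize}
\item By \eqref{inv} and \eqref{invp}, the principal coefficients of $\tilde\cL$ differ from those of $\mathfrak h^{-1}$ by $O(u^{-1})$. In the block spanned by $u\p_u$ and $x\p_x$, the difference is $O(x)=O(e^{-s})$.
\item All coefficients of $\tilde\cL$ are bounded with $m$ derivatives, apart from a contribution of $\cS$ that is small in $H^m(\R\times\mathbb H^3)$. At a horizon this follows from Lemma \ref{transport}(1), since multiplication by $\nu=ux$ turns each coordinate derivative into a bounded combination of \eqref{frame}. At infinity, the Cartesian derivatives are $O(1)\p_u+O(x^2)\p_x+O(x)\p_A$, the prefactor is comparable to $u/x$, and the lower-order coefficients are $O(x^2)+x\cO$.
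\end{itemize}
For $\cS$ we have used that all changes of frame and volume form cost only powers of $t$, and that $K$ is large.

Let $\zeta=(1-\chi(ux/2))\chi(2u/\tau_0)$, and set
\[
\cL_e=\zeta\tilde\cL+(1-\zeta)\square_{\mathfrak h}.
\]
For large $\tau_0$, this is a uniformly hyperbolic system on $\{s\ge0\}\times\mathbb H^3$. The ordinary energy estimate, commuted using the Moser inequality, gives
\begin{equation}\label{hyp}
\|e^{\Lambda s}\psi\|_{H^m}\lesssim\|e^{\Lambda s}\cL_e\psi\|_{H^{m-1}}
\end{equation}
for compactly supported $\psi$. The exponent $\Lambda$ depends only on $m$ and the coefficient bounds. Those bounds are independent of the data once $\tau_0$ is large in terms of $m$ and $\Phi_1$.

The functions $s\pm\mathsf d-e^{-s/2}$ have timelike gradients for $\cL_e$. Indeed, their squared lengths for $\mathfrak h$ are at most $-e^{-s/2}$. The perturbation changes these by $O(e^{-s})$, and only where $s$ is large. Hence, along past-directed causal curves in $\{s\ge0\}$, both $u$ and $u+2/x$ increase by at most a fixed factor.

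Let $\chi_e=1-\chi(ux)$. Extend $f$, and solve
\[
\cL_e\psi_e=(2+ux)\,ux\,\Omega^{-2}\chi_ef
\]
backwards. The solution is supported in $\{u\lesssim T',\ u+2/x\lesssim T\}$, where $e^s\lesssim T$. By \eqref{hyp}, $\phi'=\sum_e\chi_e\psi_e$ satisfies a polynomial bound in $T$. On $\cR$, the remainder is
\[
f-\cL\phi'=\Big(1-\sum_e\chi_e^2\Big)f-\sum_e[\cL,\chi_e]\psi_e .
\]
It is supported where $\tau\lesssim T'$, and it vanishes in each end where $ux<\frac12$. Outside those regions $t\lesssim\tau$. This proves Step 2.

\emph{Step 3: iteration.} Together, the two steps reduce a source in $\{t\le T\}$ to one in $\{t\le c_1\sqrt T\}$. Above a fixed threshold $T_*$, we have $c_1\sqrt T\le T^{2/3}$, and the cost of the reduction is at most $T^N$. Repeat until the source is supported in $\{t\le T_*\}$. The total cost is at most
\[
\prod_{j\ge0}T^{N(2/3)^j}=T^{3N}.
\]
On the remaining fixed compact set, use the ordinary energy estimate. The sum of all the pieces is a compactly supported solution of $\cL\phi=f$. This proves \eqref{poly}.
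\end{proof}

\section{Construction of the solution}\label{final}

We now prove Theorem \ref{main}. Given $k$, set $m=\max(m_0+2,k+4)$. Let $N,K$ be data-independent exponents for Proposition \ref{global} at the levels $m$, $m-1$ and $m-2$. Choose $B$ large in terms of $m,N,K$, then $J$ large in terms of $B$, and then $p$. Finally, construct $\Phi_1$ and choose $\tau_0$. Since $t\sim\tau+x^{-1}$ in the ends, Proposition \ref{formal} gives
\[
\cE(\Phi_1)\in H^{m-1}_{B+N}(\cR).
\]

\subsection{The reduced equations}

For $\Phi=(g,A)=\Phi_1+\phi$, we solve
\begin{equation}\label{reduced}
\cE(\Phi)-C^*C_g\phi=(1-\chi(t/t_*))\,\cE(\Phi_1),
\end{equation}
where $t_*$ is large. This equation has the form
\[
\big(L_{\Phi_1}+\gamma(\phi)\p^2\big)\phi=-\chi(t/t_*)\cE(\Phi_1)-\mathcal Q(\phi,\p\phi),\qquad \gamma(\phi)=g^{-1}-g_1^{-1}.
\]
Here $\mathcal Q$ is rational in $\phi$, polynomial in $\p\phi$, and vanishes to second order at zero. Its coefficients are polynomially bounded in $t$, with the required number of derivatives.

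Suppose $\|\phi\|_{m,B}\le\epsilon_1$. Since $B$ is large, \eqref{sob} and \eqref{moser} give
\[
\|\gamma(\phi)\|_{m,K}\lesssim\epsilon_1,\qquad \|\mathcal Q(\phi,\p\phi)\|_{m-1,B+N}\lesssim\epsilon_1^2 .
\]
Choose $\epsilon_1$ small, and then $t_*$ so large that $\|\chi(t/t_*)\cE(\Phi_1)\|_{m-1,B+N}\le\epsilon_1^2$. By Proposition \ref{global}, the map
\[
\phi\longmapsto\phi'=-\big(L_{\Phi_1}+\gamma(\phi)\p^2\big)^{-1}\big(\chi(t/t_*)\cE(\Phi_1)+\mathcal Q(\phi,\p\phi)\big)
\]
preserves this ball. For two elements $\phi,\tilde\phi$ of the ball,
\[
\|(\gamma(\phi)-\gamma(\tilde\phi))\p^2\tilde\phi'\|_{m-2,B+N}+\|\mathcal Q(\phi,\p\phi)-\mathcal Q(\tilde\phi,\p\tilde\phi)\|_{m-2,B+N}\lesssim\epsilon_1\|\phi-\tilde\phi\|_{m-1,B}.
\]
Proposition \ref{global} at level $m-1$ shows that the map is a contraction in $H^{m-1}_B$. The ball is closed in that norm. Hence \eqref{reduced} has a solution with $\|\phi\|_{m,B}\le\epsilon_1$.

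\subsection{Propagation of the gauge condition}

Let $w=C_g\phi$. Applying $G_\Phi^*$ to \eqref{reduced} gives
\[
P_\Phi^*w=G_\Phi^*\big((1-\chi(t/t_*))\cE(\Phi_1)\big),
\]
and the right-hand side vanishes for $t\ge t_*$. The operator $P^*_\Phi-P^*_{\Phi_1}$ is a perturbation of size $O(\epsilon_1)$ in $H^{m-1}_K$. Also $w\in H^{m-1}_N$, because $B$ is large. By Proposition \ref{global}, $w=0$ for $t\ge t_*$.

Thus $\cE(\Phi)=0$ there. Choose $\tau_1$ so large that $\{\tau\ge\tau_1\}\subset\cR\cap\{t\ge t_*\}$.

\subsection{Regularity at the event horizons and null infinity}

By \eqref{sob}, the derivatives of $\phi$ of order at most $k+1$ are $O(t^{-B+N})$. Passing to the coordinates $(u,x,\theta)$ costs a fixed power of $t$. Since $t\sim\tau+x^{-1}$ and $B$ is large, $\phi$ extends to the boundary as a $C^{k+1}$ tensor. It vanishes there together with these derivatives, and they decay faster than $\tau^{-k}$. Statement (1), and the attainment of the data in (2) and (3), are therefore inherited from $\Phi_1$.

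In each end, $(\Omega^2g)_{uu}=O(x^2)$. On the boundary, $(\Omega^2g)(\p_u,\cdot)=dx$. Thus the boundary is null and $u$ is an affine parameter. On $\mathcal I^+$, the induced metric is $\mathring g$ and $\p_u$ is the gradient of $\Omega$. So $\mathcal I^+$ is future complete.

For large $\tau_1$, the field $\p_t$ is timelike at all interior points, since $(\Omega^2g)_{uu}=-x^2(1+O(x)+o(1))$ in the ends. Given an interior point, choose a compact $\Omega^2g_0$-timelike curve from it to $\mathcal I^+$. By (1), all sufficiently late time translates of this curve are timelike for $\Omega^2g$. Following $\p_t$ and then one of these translates proves (4).

\subsection{Smooth solutions}

Suppose that $\|\mathfrak d\|_p<\infty$ for all $p$. Choose $\Phi_1$ to solve the equations to infinite order at the boundary, and fix $\tau_0$ and the solution $\phi$ constructed above. Proposition \ref{global} holds for every $m'\ge m$ with this same $\tau_0$, although its exponents may now depend on the data.

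For any $m'\ge m$ and any sufficiently large $B'$, the contraction argument gives an arbitrarily small $\tilde\phi\in H^{m'}_{B'}$ that solves \eqref{reduced} with a larger parameter $\tilde t_*$. The difference satisfies
\[
(L_{\Phi_1}+\cS)(\phi-\tilde\phi)=0\qquad\text{for }t\ge\tilde t_*,
\]
where $\cS$ is small in $H^{m-2}_K$. By Proposition \ref{global}, $\phi=\tilde\phi$ for $t\ge\tilde t_*$.

On the compact set $\cR\cap\{t\le\tilde t_*+1\}$, the field $\phi$ is a $C^2$ solution of a smooth quasilinear wave system. It is $H^{m'}$ near the future boundary. Persistence of regularity for such systems \cite{Ho} shows that it is $H^{m'}$ throughout. Hence $\phi\in H^{m'}_{B'}$ for all $m'$ and $B'$, and the conclusions hold for every $k$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
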